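# Nilpotent blocks and the degrees of height zero characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Malle and Navarro conjectured that a $p$-block is nilpotent if and only if all its height zero characters have the same degree. We prove this for $p$-solvable groups. Using a recent theorem of Zhang and Zhou, we deduce that a block of an arbitrary finite group is nilpotent if and only if it has one simple module and one height zero degree. In particular, the character table of a finite group determines which of its blocks are nilpotent.

## 1. Introduction

All groups are finite and $p$ is a prime. A $p$-block $B$ of $G$ is *nilpotent* if $N_G(Q,b_Q)/C_G(Q)$ is a $p$-group for every $B$-subpair $(Q,b_Q)$. We write $l(B)=|\mathrm{IBr}(B)|$. A character $\chi$ is *modularly irreducible* if its restriction $\chi^\circ$ to the $p$-regular elements is an irreducible Brauer character.

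By Broué and Puig [BP], a nilpotent block has $l(B)=1$, and its height zero characters are modularly irreducible. They therefore all have the same degree. In 2009, Malle and Navarro [MN] asked for a characterization of nilpotent blocks that is visible in the character table. They conjectured that equality of the height zero degrees is one.

### Previous results

The conjecture is known in the following cases:

* principal blocks, and blocks with normal defect group [MN];
* blocks with abelian defect groups, by [MN] together with [OT] and [KM];
* blocks of quasisimple groups, apart from possible exceptions among quasi-isolated blocks of exceptional groups at bad primes [MN, Gr].

For $p$-solvable groups, Malle and Navarro showed that it would follow from a positive answer to a large orbit question [MN, Question 10.1]. Suppose that a group with a normal $p$-complement $K\ne1$ and Sylow $p$-subgroup $P$ acts faithfully and completely reducibly on a finite module $V$ of characteristic $p$. Is there $v\in C_V(P)$ with $|C_K(v)|^2<|K|$? The answer is yes if $K$ is nilpotent [DN] or if $P=1$ [HP, JY]. To my knowledge, the conjecture has remained open even for solvable groups.

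For arbitrary groups, Kessar, Linckelmann and Navarro [KLN] characterized nilpotent blocks by character degrees together with the order of the focal subgroup. That order is not known to be determined by the character table. Sambale [S2] proposed another character table criterion, also conjectural.

### New results

**Theorem A.** *Let $B$ be a $p$-block of a $p$-solvable group. The following are equivalent.*

1. *$B$ is nilpotent.*
2. *All height zero characters in $B$ have the same degree.*
3. *All height zero characters in $B$ are modularly irreducible.*

**Theorem B.** *Let $B$ be a $p$-block of an arbitrary finite group $G$. The following are equivalent.*

1. *$B$ is nilpotent.*
2. *$l(B)=1$ and all height zero characters in $B$ have the same degree.*
3. *The decomposition matrix of $B$ is a single column, and each entry is $1$ or divisible by $p$.*

*In particular, the character table of $G$ determines which blocks of $G$ are nilpotent.*

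Theorem B uses the preprint [ZZ], whereas Theorem A uses only published results. We do not prove the Malle–Navarro conjecture for all finite groups. By Theorem B, what remains is to show that equal height zero degrees force $l(B)=1$.

### Method

We start from the idea of Sambale [S1, Section 4]. He uses the Halasi–Podoski regular orbit on pairs of vectors to find a single element of a $p$-group with small coprime stabilizer, and tests the block at that element. We do the same with linear characters of $O_p(G)$.

The new difficulty is that a height zero character arises only from a vector fixed by a Sylow $p$-subgroup. We do not answer the large orbit question above. Instead we show that irreducibility of the relevant induced characters has consequences for two kinds of subgroups in which large orbits are available. The first is the centralizer of the Sylow $p$-subgroup. Once that is central, the second is an invariant Sylow $q$-subgroup. This last step rests on a degree formula for fixed-point-free actions (Proposition 4).

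## 2. Quoted results

We write $K_v$ for the stabilizer of $v$ in $K$, and $n_q$ for the $q$-part of an integer $n$. If $S$ acts on $H$, then $HS$ is the semidirect product. Clifford theory and the elementary facts on coprime action are used freely; see [I]. Block algebras are taken over a sufficiently large complete discrete valuation ring $\mathcal O$ of characteristic $0$, with algebraically closed residue field $k$ of characteristic $p$.

**(R1)** (Halasi–Podoski [HP].) If a $p'$-group $K$ acts faithfully on a finite $\mathbb F_p$-space $V$, then $K_v\cap K_w=1$ for some $v,w\in V$.

**(R2)** (See [R].) If a $p$-group $S$ acts on a $p'$-group $K$ with $C_K(S)=1$, then $K$ is solvable.

**(R3)** (Glauberman; [I, Theorem 13.1].) If a $p$-group $S$ acts on a $p'$-group $X$, there is a bijection from the $S$-invariant irreducible characters of $X$ to $\mathrm{Irr}(C_X(S))$. It sends each character to a constituent of its restriction.

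**(R4)** (Fong reduction; [L, Section 10.6] and [N1, Theorem 10.20].) A block of a $p$-solvable group is Morita equivalent over $\mathcal O$ to a block $B_1$ of a $p$-solvable group $G_1$ such that $Z=O_{p'}(G_1)$ is central and $\mathrm{Irr}(B_1)=\mathrm{Irr}(G_1|\lambda)$ for some $\lambda\in\mathrm{Irr}(Z)$.

**(R5)** Morita equivalences of blocks over $\mathcal O$ preserve decomposition matrices and heights [Br]. A block that is Morita equivalent over $\mathcal O$ to the group algebra of a $p$-group is nilpotent (Puig [P, Theorem 8.2]).

**(R6)** (Zhang–Zhou [ZZ, Theorem 1.1].) A block $B$ with $l(B)=1$ is Morita equivalent over $\mathcal O$ to a block of a solvable group.

Results (R1), (R2) and (R6) depend on the classification of finite simple groups.

We also need a form of the standard reduction of character triples.

**Lemma 1.** *Let $N\trianglelefteq T$ and let $\eta\in\mathrm{Irr}(N)$ be $T$-invariant. Assume that $\eta$ extends to the preimage of a Sylow $p$-subgroup of $T/N$. Then there are a group $T^*$, a central $p'$-subgroup $A$ of $T^*$, a character $\alpha\in\mathrm{Irr}(A)$ and an isomorphism $T/N\cong T^*/A$ with the following properties.*

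*For $N\le X\le T$, let $X^*/A$ correspond to $X/N$. There are bijections $\mathrm{Irr}(X|\eta)\to\mathrm{Irr}(X^*|\alpha)$, $\chi\mapsto\chi^*$, which commute with conjugation by $T/N$ and satisfy $\chi(1)=\eta(1)\chi^*(1)$. If $\chi$ is modularly irreducible, so is $\chi^*$.*

*Proof.* The class in $H^2(T/N,\mathbb C^\times)$ attached to $\eta$ restricts trivially to a Sylow $p$-subgroup. Its order $m$ is therefore prime to $p$. Represent it by a factor set with values in the group $A$ of $m$-th roots of unity.

The corresponding central extension $\hat T$ of $T$ by $A$ contains $N\times A$, with $N\trianglelefteq\hat T$, and $\eta$ extends to some $\hat\eta\in\mathrm{Irr}(\hat T)$; see [N2, Chapter 5]. Let $\alpha^{-1}$ be the character of $A$ below $\hat\eta$, and put $T^*=\hat T/N$.

Let $\hat X$ be the preimage of $X$. By Gallagher's theorem, $\beta\mapsto\hat\eta_{\hat X}\beta$ is a bijection $\mathrm{Irr}(\hat X/N)\to\mathrm{Irr}(\hat X|\eta)$. The product has $A$ in its kernel exactly when $\beta$ lies over $\alpha$. Define $\chi^*$ by $\chi=\hat\eta_{\hat X}\chi^*$. All the assertions follow from this formula. ∎

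## 3. Large orbits

The first lemma turns a regular orbit on pairs into one large orbit on vectors; compare [DN, JY].

**Lemma 2.** *Let a $p'$-group $K\neq1$ act on a finite $\mathbb F_p$-space, and suppose that $K_v\cap K_w=1$. Then $|K:K_u|^2>|K|$ for some $u\in\{v,w,v+w\}$.*

*Proof.* If neither $v$ nor $w$ works, then $|K_v||K_w|\ge|K|$, so $K=K_vK_w$. Thus the space of homomorphisms between the semisimple modules $\mathbb F_p[K/K_v]$ and $\mathbb F_p[K/K_w]$ has dimension one. Their augmentation submodules therefore have no common constituent.

Hence the spans of $\{gv-v:g\in K\}$ and $\{gw-w:g\in K\}$ intersect in $0$. If $g$ fixes $v+w$, then $gv-v=w-gw$ lies in this intersection, so $g\in K_v\cap K_w=1$. Thus $u=v+w$ works. ∎

The next result is a case of the theorem of Dolfi and Navarro [DN]. We include a short proof. The use of the pair $(v,v+w)$ comes from [HP].

**Proposition 3.** *Let a $p$-group $S$ act on a $q$-group $Q$, where $q\ne p$ is prime. Let $V$ be a finite $\mathbb F_p[QS]$-module. Then $Q_v\cap Q_w=C_Q(V)$ for some $v,w\in C_V(S)$.*

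*Proof.* Call $x\in V^2=V\oplus V$ *good* for $(Q,S,V)$ if $S$ fixes $x$ and $Q_x=C_Q(V)$. We use induction on $\dim V$. We may assume that $Q\neq1$ acts faithfully.

Let $V_0$ be the socle of $V$ and let $N_0=C_Q(V_0)$. The submodule $[V,N_0]$ meets $C_V(N_0)\supseteq V_0$ trivially, so it is zero. Thus $N_0=1$. If $V$ is reducible, write $V_0$ as a direct sum of irreducible modules. Each has a good pair by induction, and the sum of these pairs is good for $V$. So assume that $V$ is irreducible.

Suppose first that $V_N$ is not homogeneous for some $N\le Q$ normal in $QS$. The group $QS$ permutes the homogeneous components transitively. There are two cases.

*Case 1: $Q$ is intransitive on the components.* Summing the components in each $Q$-orbit gives
$$V=\bigoplus_{sS_1\in S/S_1}sV_1,$$
where $S_1<S$ and $V_1$ is a $QS_1$-module. Let $x_1$ be good for $(Q,S_1,V_1)$. Then $x=\sum_{sS_1} sx_1$ is fixed by $S$, and $Q_x=\bigcap_s C_Q(sV_1)=1$.

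*Case 2: $Q$ is transitive on the components.* Their number is a power of $q$, so $S$ stabilizes one of them, say $V'$. Let $T<Q$ be its stabilizer in $Q$. Put $M=T\Phi(Q)$ and $V_1=\sum_{m\in M}mV'$. Then $M$ is a proper, normal, $S$-invariant subgroup of $Q$, and
$$V=\bigoplus_{gM\in Q/M}gV_1 .$$

Choose a good pair $(v,w)$ for $(M,S,V_1)$. Since $C_{V_1}(S)\neq0$, we may take $v\ne0$. The pair $(v,v+w)$ is also good. It is not $M$-conjugate to $(v,w)$, because an element fixing $v$ and sending $w$ to $v+w$ has order divisible by $p$.

Let $\Omega_1$ and $\Omega_2$ be the $M$-orbits of these two pairs. The set
$$\Omega_1\times\prod_{gM\ne M}g\Omega_2\subseteq V^2$$
is $S$-invariant and has $q$-power size. It therefore contains an $S$-fixed point $x$. An element $g\in Q_x\setminus M$ would give $g\Omega_1\cap g\Omega_2\ne\emptyset$, which is impossible. So $Q_x\le M$. Then $Q_x$ centralizes every $gV_1$, and hence $Q_x=1$.

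We may now assume that every subgroup of $Q$ normal in $QS$ acts homogeneously. If such a subgroup is abelian, it is then cyclic and acts freely on $V\setminus\{0\}$. In particular $Z(\Phi(Q))$ is cyclic. This implies that $F=\Phi(Q)$ is cyclic [Hu, III.7.8], say $F=\langle u\rangle$.

Take $0\ne v\in C_V(S)$ and put $X=Q_v$. Then $X$ is $S$-invariant and $X\cap F=1$, so $X$ is elementary abelian. The group $C_X(F)F$ is abelian and normal in $QS$, so it acts freely on $V\setminus\{0\}$. Therefore $C_X(F)=1$.

Suppose that $q$ is odd and $X\neq1$. As $\mathrm{Aut}(F)$ is cyclic, $|X|=q$. So $XF$ is nonabelian with a cyclic subgroup of index $q$. Its elements of order dividing $q$ form a subgroup $C_q\times C_q$, which is normal in $QS$. This is a contradiction. Hence $(v,0)$ is good when $q$ is odd.

If $q=2$, then $S$ has odd order and centralizes $F$. So $uv\in C_V(S)$. If $x\in X$ fixes $uv$, then $(xux^{-1})v=uv$. Thus $x$ centralizes $u$, and $x=1$. Hence $(v,uv)$ is good. ∎

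## 4. A degree formula for fixed-point-free actions

In this section we assume the following.

**(F)** A $p$-group $S$ acts on a $p'$-group $H$, the subgroup $Z=C_H(S)$ is central in $H$, and $\lambda\in\mathrm{Irr}(Z)$.

By coprime action $C_{H/Z}(S)=1$, so $H$ is solvable by (R2). Call a subgroup $X$ *admissible* if it is $S$-invariant and $Z\le X\le H$. By (R3), an admissible $X$ has exactly one $S$-invariant irreducible character over $\lambda$. Denote it by $\chi^{(X)}$, and its degree by $d(X)$.

Let $q$ be a prime. By the coprime Sylow theorems, $X/Z$ has a unique $S$-invariant Sylow $q$-subgroup $X[q]/Z$. It contains every $S$-invariant $q$-subgroup of $X/Z$. Consequently
$$X[q]=X\cap H[q],\qquad |H:X|_q=|H[q]:X[q]|. \tag{1}$$

Let $N\trianglelefteq X$, with both groups admissible. The irreducible constituents of the restriction of $\chi^{(X)}$ to $N$ form an $S$-invariant set of size prime to $p$. So $\chi^{(X)}$ lies over $\chi^{(N)}$. The stabilizer $I$ of $\chi^{(N)}$ in $X$ is admissible, and $\chi^{(I)}$ also lies over $\chi^{(N)}$. By the Clifford correspondence and uniqueness, $\chi^{(I)}$ induces $\chi^{(X)}$. Hence
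$$d(X)=|X:I|\,d(I). \tag{2}$$

The following formula is analogous to the DeMeyer–Janusz theorem [DJ] on Sylow subgroups of groups of central type.

**Proposition 4.** *Under* (F), *we have $d(X)_q=d(X[q])$ for every admissible $X$ and every prime $q$.*

*Proof.* An admissible subgroup again satisfies (F), so it suffices to treat $X=H$. We use induction on $|H:Z|$, over all configurations (F). We may assume that $H>Z$ and $q\ne p$.

Let $M/Z\le H/Z$ be a minimal normal subgroup of $HS/Z$. It is an elementary abelian $r$-group for some prime $r\ne p$. Put $\mu=\chi^{(M)}$, so that $\mu(1)$ is a power of $r$. Let $I$ be the stabilizer of $\mu$ in $H$.

By coprimality $\mu$ extends to $MS$, so Lemma 1 applies to $M\trianglelefteq IS$ and $\mu$. We have $(MS)^*=A\times S^*$ with $S^*\cong S$. Since $C_{I/M}(S)=1$, we have $C_{I^*}(S^*)=A$. Thus $(I^*,S^*,A,\alpha)$ satisfies (F).

For admissible $X$ with $M\le X\le I$, Lemma 1 gives $d(X)=\mu(1)d(X^*)$. Also $I^*[q]=(M\,I[q])^*$. Since $|I^*:A|<|H:Z|$, induction gives
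$$\left(\frac{d(I)}{\mu(1)}\right)_q=\frac{d(M\,I[q])}{\mu(1)}. \tag{3}$$

*Suppose that $q=r$.* Then $M\le I[q]$, and (3) says that $d(I)_q=d(I[q])$. By (1), the stabilizer of $\mu$ in $H[q]$ is $I[q]$. Applying (2) to $H$ and to $H[q]$ gives
$$d(H)_q=|H:I|_q\,d(I)_q=|H[q]:I[q]|\,d(I[q])=d(H[q]).$$

*Suppose that $q\ne r$*, and put $Y=H[q]$. Since $M/Z$ is abelian, the $r$-group $\mathrm{Irr}(M/Z)$ acts transitively on $\mathrm{Irr}(M|\lambda)$ by multiplication. The $r'$-group $YS/Z$ acts compatibly on both. By Glauberman's lemma [I, Lemma 13.8], it fixes a member of $\mathrm{Irr}(M|\lambda)$. This member is $S$-invariant, so it is $\mu$.

Hence $Y\le I$. Thus $I[q]=Y$ and $q\nmid|H:I|$. By (2) and (3),
$$d(H)_q=d(MY)/\mu(1).$$
It remains to show that $d(MY)=\mu(1)d(Y)$.

Both $M$ and $Y$ are nilpotent, because $Z$ is central. Write $Z=Z_q\times Z_{q'}$, $M=L\times Z_q$ and $Y=R\times Z_{q'}$, where $L$ is a $q'$-group and $R$ is a $q$-group. Then $MY=L\rtimes R$, and both $L$ and $R$ are $S$-invariant.

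The character $\mu_L$ is irreducible and $R$-invariant. It has a unique extension $\hat\mu$ to $LR$ whose determinant has order prime to $q$ [I, Corollary 8.16]. By uniqueness, $\hat\mu$ is $S$-invariant. In a representation affording $\hat\mu$, the group $Z_q$ acts by scalar matrices of determinant $1$. Since $q\nmid\mu(1)$, it acts trivially.

Let $\beta\in\mathrm{Irr}(R)$ be the restriction of $\chi^{(Y)}$, viewed as a character of $LR/L$. By Gallagher's theorem, $\hat\mu\beta$ is irreducible. It is $S$-invariant. It also lies over $\lambda$: on $Z_{q'}$ this comes from $\hat\mu$, and on $Z_q$ it comes from $\beta$. Therefore $\chi^{(MY)}=\hat\mu\beta$, which has degree $\mu(1)d(Y)$. ∎

## 5. Reducible induction from vector stabilizers

The next lemma is a weak form of a theorem of Isaacs and Navarro [IN] on irreducible induction and the Glauberman correspondence. We prove it directly.

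**Lemma 5.** *Let a $p$-group $S$ act on a $p'$-group $H$, and put $C=C_H(S)$. Let $X\le H$ and $\theta\in\mathrm{Irr}(X)$ be $S$-invariant. If $\theta^H$ is irreducible, then $|C:C\cap X|^2\le|C:Z(C)|$.*

*Proof.* Since $H$ is a $p'$-group, we may work over $k$. Put $\chi=\theta^H$, and let $M=\bigoplus_{hX\in H/X}hM_0$ be the corresponding simple induced module. Let $e\in kH$ and $e_\theta\in kX$ be the central primitive idempotents of $\chi$ and $\theta$. Put $f=ee_\theta$. Both $e$ and $f$ are fixed by $S$.

By Frobenius reciprocity, $\theta$ occurs once in $\chi_X$. So under the isomorphism $kHe\cong\mathrm{End}_k(M)$, the element $f$ is the projection onto $M_0$ along the other summands. Hence the elements $hfh^{-1}$, for $hX\in H/X$, are orthogonal idempotents with sum $e$.

The group $S$ permutes these idempotents as it permutes $H/X$. An $S$-invariant coset has size prime to $p$, so it contains an element of $C$. The Brauer homomorphism $\mathrm{Br}:(kH)^S\to kC$ kills sums over nontrivial $S$-orbits. Therefore
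$$\mathrm{Br}(e)=\sum_{c(C\cap X)\in C/(C\cap X)}c\,\mathrm{Br}(f)\,c^{-1},$$
and the summands are orthogonal idempotents.

The coefficient of $1$ in $\mathrm{Br}(e)$ is $\chi(1)^2/|H|\ne0$. So $\mathrm{Br}(e)$ is a nonzero central idempotent of $kC$, and acts as the identity on some simple $kC$-module $M'$. The displayed formula decomposes $M'$ into $|C:C\cap X|$ subspaces of equal dimension. Thus
$$|C:C\cap X|^2\le(\dim M')^2\le|C:Z(C)|.\qquad ∎$$

The following theorem takes the place of the large orbit question.

**Theorem 6.** *Let a $p$-group $S$ act on a $p'$-group $H$, and let $V$ be a finite $\mathbb F_p[HS]$-module. Assume that $Z=C_H(V)$ is central in $HS$, and let $\lambda\in\mathrm{Irr}(Z)$. Suppose that $\theta^H$ is irreducible for every $v\in C_V(S)$ and every $S$-invariant $\theta\in\mathrm{Irr}(H_v|\lambda)$. Then $H=Z$.*

*Proof.* Put $C=C_H(S)$ and $W=C_V(S)$. For $v\in W$, the character $\lambda^{H_v}$ is $S$-invariant of degree prime to $p$. It therefore has an $S$-invariant irreducible constituent. By the hypothesis and Lemma 5,
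$$|C:C_v|^2\le|C:Z|\qquad\text{for all }v\in W. \tag{4}$$

The group $C/Z$ acts faithfully on $W$. Indeed, suppose that $c\in C$ centralizes $W$. Then $[V,\langle c\rangle]$ is $S$-invariant and meets $W$ trivially. Since $S$ is a $p$-group, this subspace is zero, and so $c\in Z$.

If $C>Z$, then (R1) and Lemma 2, applied to $C/Z$ on $W$, contradict (4). Hence $C=Z$, and (F) holds.

For $v\in W$, the subgroup $H_v$ is admissible. The character induced from $\chi^{(H_v)}$ to $H$ is irreducible, $S$-invariant and lies over $\lambda$. Therefore
$$d(H)=|H:H_v|\,d(H_v).$$
Suppose that a prime $q$ divides $|H:Z|$, and put $Y=H[q]$. Taking $q$-parts, and using (1) and Proposition 4, we obtain $d(Y)=|Y:Y_v|\,d(Y_v)$. Since $Z$ is central, it follows that
$$|Y:Y_v|^2\le d(Y)^2\le|Y:Z|\qquad\text{for all }v\in W.$$
But $Y/Z$ is a nontrivial $S$-invariant $q$-group acting faithfully on $V$. Proposition 3 and Lemma 2 give a vector in $W$ that violates this inequality. Hence $H=Z$. ∎

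## 6. Proofs of the main theorems

The next proof adapts the reduction in [MN, Section 10] to modular irreducibility and concludes with Theorem 6.

**Proposition 7.** *Let $G$ be $p$-solvable with $Z=O_{p'}(G)$ central, and let $\lambda\in\mathrm{Irr}(Z)$. Suppose that every character in $\mathrm{Irr}(G|\lambda)$ of degree prime to $p$ is modularly irreducible. Then $G/Z$ is a $p$-group.*

*Proof.* We use induction on $|G:Z|$. Put $U=O_p(G)$ and $K/U=O_{p'}(G/U)$, and let $P$ be a Sylow $p$-subgroup of $G$. Since $Z$ is central, $O_{p',p}(G)=Z\times U$. The Hall–Higman lemma gives $C_G(U)\le ZU$. In particular we may assume that $U\ne1$.

*Step 1. Every $\psi\in\mathrm{Irr}(KP|\lambda)$ of degree prime to $p$ is modularly irreducible.*

Since $KP/K$ is a $p$-group, $\eta=\psi_K$ is irreducible. Its stabilizer $T$ in $G$ contains $KP$, so $O_p(G/K)\le T/K$. Hence $O_{p'}(T/K)$ centralizes $O_p(G/K)$. As $O_{p'}(G/K)=1$, the Hall–Higman lemma gives $O_{p'}(T/K)=1$.

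The character $\eta$ extends to $KP$, so Lemma 1 applies to $K\trianglelefteq T$ and $\eta$. The resulting group $T^*$ is $p$-solvable with $O_{p'}(T^*)=A$.

Let $\chi^*\in\mathrm{Irr}(T^*|\alpha)$ have degree prime to $p$, and let $\chi\in\mathrm{Irr}(T|\eta)$ correspond to it. Then $\chi^G$ is irreducible and lies over $\lambda$. Its degree $|G:T|\eta(1)\chi^*(1)$ is prime to $p$. Thus $\chi^G$ is modularly irreducible, and hence so are $\chi$ and $\chi^*$.

Since $|T^*:A|=|T:K|<|G:Z|$, induction shows that $T/K$ is a $p$-group. So $T=KP$. Now $\psi^G$ is irreducible of degree prime to $p$ and lies over $\lambda$. It is therefore modularly irreducible, and so is $\psi$.

*Step 2. $K=ZU$.*

Write $K=U\rtimes H$ by the Schur–Zassenhaus theorem. Then $C_H(U)=Z$. Define $L$ by
$$L/\Phi(U)=C_{U/\Phi(U)}(H)=C_{U/\Phi(U)}(K).$$
Then $L\trianglelefteq G$. Put $E=U/L$ and $\Gamma=KP/L$, and identify $H$ with its image in $\Gamma$. The group $E$ is elementary abelian. By coprime action, $C_E(H)=1$ and $C_H(E)=Z$.

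The Frattini argument gives $\Gamma=E\,N_\Gamma(H)$, and $E\cap N_\Gamma(H)=C_E(H)=1$. Also $N_\Gamma(H)/H\cong KP/K$ is a $p$-group. Hence
$$\Gamma=E\rtimes(HS)$$
for a $p$-group $S$ normalizing $H$. Let $V=\mathrm{Irr}(E)$, so that $C_H(V)=Z$. We verify the hypothesis of Theorem 6.

Let $v\in C_V(S)$, and let $\theta\in\mathrm{Irr}(H_v|\lambda)$ be $S$-invariant. The stabilizer of $v$ in $\Gamma$ is $\Gamma_v=E\rtimes(H_vS)$. Extend $v$ to a linear character $\hat v$ of $\Gamma_v$ that is trivial on $H_vS$. By coprimality, $\theta$ extends to a character $\hat\theta$ of $H_vS\cong\Gamma_v/E$. By the Clifford correspondence,
$$\psi=(\hat v\hat\theta)^\Gamma$$
is irreducible. Since $\Gamma=H\Gamma_v$ and $H\cap\Gamma_v=H_v$, we have $\psi_H=\theta^H$.

In particular, $\psi$ lies over $\lambda$ and has degree prime to $p$. By Step 1 it is modularly irreducible. The normal $p$-subgroup $E$ acts trivially on every simple $k\Gamma$-module. So $\psi_{HS}$ is modularly irreducible, and hence irreducible. Its degree is prime to $p$ and $HS/H$ is a $p$-group, so $\psi_H=\theta^H$ is irreducible.

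Theorem 6 now gives $H=Z$, which proves Step 2.

Thus $K=O_{p',p}(G)$, and both $O_p(G/K)$ and $O_{p'}(G/K)$ are trivial. Since $G$ is $p$-solvable, $G=K=Z\times U$. ∎

**Proof of Theorem A.** The implication (1)⇒(2) is due to Broué and Puig [BP].

Assume (2), and let $\chi\in\mathrm{Irr}(B)$ have height zero. By the Fong–Swan theorem, $\chi^\circ=\psi_1^\circ+\dots+\psi_t^\circ$ for some modularly irreducible $\psi_i\in\mathrm{Irr}(B)$. Comparing $p$-parts of degrees shows that some $\psi_i$ has height zero. Then $\psi_i(1)=\chi(1)$, so $t=1$. This proves (3).

Assume (3). By (R5), the block $B_1$ in (R4) also satisfies (3). Its characters of degree prime to $p$ have height zero, so Proposition 7 gives $G_1=Z\times P$ with $P$ a $p$-group. Hence $B_1\cong\mathcal OP$. Thus $B$ is Morita equivalent over $\mathcal O$ to $\mathcal OP$, and is nilpotent by (R5). ∎

**Proof of Theorem B.** Each of the three conditions implies $l(B)=1$. Write $\mathrm{IBr}(B)=\{\varphi\}$ and $\chi^\circ=d_\chi\varphi$ for $\chi\in\mathrm{Irr}(B)$. Since $\varphi$ is an integral combination of the $\chi^\circ$, some $d_\chi$ is prime to $p$. Hence $\chi$ has height zero exactly when $p\nmid d_\chi$. Now (1)⇒(3) follows from [BP], and (3)⇒(2) is immediate.

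Assume (2). Then $d_\chi$ is constant on the height zero characters of $B$. By (R6), $B$ is Morita equivalent over $\mathcal O$ to a block $B'$ of a solvable group. By (R5), $B'$ has one irreducible Brauer character, and its height zero characters have equal decomposition numbers. They therefore have equal degrees.

By the proof of Theorem A, $B'$ is Morita equivalent over $\mathcal O$ to the group algebra of a $p$-group. The same then holds for $B$, which is nilpotent by (R5).

Finally, the character table determines the $p$-regular classes and the partition of $\mathrm{Irr}(G)$ into blocks. The number $l(B)$ is the rank of the submatrix whose rows are indexed by $\mathrm{Irr}(B)$ and whose columns are the $p$-regular classes. The height zero characters are those whose degree has the least $p$-part in $\mathrm{Irr}(B)$. So condition (2) can be read from the table. ∎
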